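\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amssymb,mathtools,shuffle}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Zb}{\overline{\mathbb{Z}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\CF}{\mathrm{CF}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\GL}{\mathrm{GL}}
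\newcommand{\SL}{\mathrm{SL}}
\newcommand{\hh}{\mathsf{h}}
\DeclareMathOperator{\BarC}{Bar}
\DeclareMathOperator{\Har}{Har}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\coLie}{coLie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\re}{re}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title[{The motivic Galois group of mixed Tate motives over $\Z[1/N]$}]{The motivic Galois group of mixed Tate motives over $\Z[1/N]$ and its action on the fundamental groups of punctured lines with good reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hirose and Sato proved that confluence relations give all relations among motivic Euler sums, and so described the motivic Galois group of mixed Tate motives over $\Z[1/2]$ by explicit equations. We prove a theorem of this kind for every $\Z[1/N]$, and more generally for the $S$-integers of every number field. The punctures may be algebraic numbers, but all curves and families have good reduction outside $S$. We show that the iterated integrals on these curves generate all effective motivic periods over the integral closure of the ring of $S$-integers, and that all their relations follow from the elementary properties of iterated integrals and the confluence relations of linear families. We also show that the extension of scalars cannot be avoided.
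\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Basic idea of confluence relations with good reduction}

To obtain a confluence relation, one lets the arguments of an iterated integral depend polynomially on a variable $z$, solves the resulting differential equation, and compares two values of $z$. Hirose and Sato introduced these relations for multiple zeta values \cite{HS1}. In \cite{HS2} they proved that the family with arguments $0,-1,z,-z^2$ yields every linear relation among motivic Euler sums. All the integrals in these relations are unramified outside $2$, and by a theorem of Deligne \cite{De} they span the affine ring of the prounipotent motivic Galois group of $\Z[1/2]$. The confluence relations are therefore equations for this group. In this article we obtain such equations for an arbitrary set of primes and an arbitrary number field.

Let $R$ be a subring of $\Qb\subset\C$. We call a finite set $X\subset R$ \emph{good} if the difference of any two distinct elements of $X$ is a unit of $R$. This says that $\mathbb{P}^1\setminus(X\cup\{\infty\})$ has good reduction at every prime of $R$. We consider the functions
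\[
I(\infty;p_1(z),\dots,p_k(z);p_{k+1}(z)),\qquad p_i(z)=a_i+b_iz\in R[z],
\]
where each nonzero difference $p_i-p_j$ is a unit or a unit times $z-c$, and the roots $c$ are nonzero and form a good set together with $0$. Integrating the differential equation from $z=\infty$ to $z=0$ gives a relation in which only iterated integrals on good sets occur. These are our confluence relations; see (R4) in Section \ref{sec:def}.

\subsection{Confluence relations for motivic iterated integrals and their consequences}

Let $F$ be a number field, $S$ a set of finite places of $F$, and $R$ the integral closure of $\cO_{F,S}$ in $\Qb$. The basic example is $R=\Zb[1/N]$, where $N\geq1$ and $\Zb$ is the ring of all algebraic integers. Let $\cH(R)$ be the algebra of effective motivic periods of mixed Tate motives over $R$. It contains $\cH(\cO_{F,S})$.

\begin{thm}[see Theorem \ref{thm:main}]\label{thm:intro}
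The motivic iterated integrals on good subsets of $R$ generate $\cH(R)$. The ideal of all relations among them is generated by the confluence relations over $R$ and by three elementary rules: the shuffle product, forgetting a puncture, and the local monodromy.
\end{thm}

There is no condition on $S$ or on the weight. For example, the case $N=1$ says that all periods of everywhere unramified mixed Tate motives, over all number fields, come from sets of algebraic integers whose differences are units, and that all their relations can be proved without leaving this class of sets. In bounded weight one curve is enough.

\begin{cor}\label{cor:curve}
Suppose that $S$ is finite. For each $k$ there is a good set $X\subset R$ such that every element of $\cH(\cO_{F,S})$ of weight at most $k$ is a polynomial in motivic iterated integrals on $\mathbb{P}^1\setminus(X\cup\{\infty\})$.
\end{cor}

Let us compare this with earlier results. Complete systems of relations with prescribed ramification are known for $\Z[1/2]$ \cite{HS2,Hi1} and, by the recent proofs of the Deligne--Drinfeld conjecture, for $\Z$ \cite{OA,Hi3}. Generation by unramified iterated integrals is known for $\Z$ and for certain cyclotomic rings \cite{Br1,De,Hi2}. Dan-Cohen \cite{DC} formulated a generation conjecture in which $F$ is kept and $S$ is enlarged; here $S$ is kept and $F$ is enlarged.

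The closest result is due to Kupers, Rudenko and Sierra \cite{KRS1,KRS2}, who present the motivic Lie coalgebra of a number \emph{field} by correlators and decomposition relations (see also \cite{Ao}). Modulo products, our confluence relations are decomposition relations. Their presentation does not restrict ramification: the points needed to express a period over $\Z[1/N]$, or to prove a relation, may collide modulo any prime. We use their theorem as an input, and the homological part of our proof is modelled on their approach and on \cite{GKRW}. What is new is that both generators and relations can be taken to have good reduction outside a given $S$.

One would like to take the punctures in $\Z[1/N]$ itself. This is impossible in general, even if a fixed number field is adjoined.

\begin{prop}\label{prop:sharp}
Let $F$ be a number field of degree $d$, and let $N$ be an odd integer with more than $2^d$ distinct prime factors. Then the algebra generated by the motivic iterated integrals on good subsets of $\cO_F[1/N]$ does not contain $\cH(\Z[1/N])$.
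\end{prop}

\subsection{Actions of the motivic Galois groups on the fundamental groups}

For a ring $\cO$ of the kinds above, the motivic Galois group of mixed Tate motives over $\cO$ is $\mathbb{G}_m\ltimes\cU(\cO)$, with $\cU(\cO)$ prounipotent. For a good set $X\subset\cO$, it acts on the de Rham fundamental groupoid of $\mathbb{P}^1\setminus(X\cup\{\infty\})$ with tangential base points at the punctures. The factor $\mathbb{G}_m$ acts by the grading. Let $\mathbf{k}$ be a commutative $\Q$-algebra. The action of $g\in\cU(\cO)(\mathbf{k})$ is determined by the group-like series
\[
\Phi_{X,x}=g({}_\infty1_x)\in\mathbf{k}\langle\langle e_a\mid a\in X\rangle\rangle\qquad(x\in X),
\]
where ${}_\infty1_x$ is the canonical de Rham path.

Let $\CF_R(\mathbf{k})$ be the set of all families $(\Phi_{X,x})$ of group-like series, indexed by the good sets $X\subset R$ and $x\in X$, which are compatible with forgetting punctures and whose coefficients satisfy the confluence relations (R4), the paths being ignored.

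\begin{thm}\label{thm:galois}
Let $S$ be finite, $\cO=\cO_{F,S}$, and $R$ the integral closure of $\cO$ in $\Qb$.
\begin{enumerate}
\item The map $g\mapsto(g({}_\infty1_x))_{X,x}$ is a bijection $\cU(R)(\mathbf{k})\simeq\CF_R(\mathbf{k})$.
\item Let $\Gal(\Qb/F)$ act on $\CF_R$ through the punctures. Then $\cU(\cO)$ is the largest quotient group of $\CF_R$ on which this action is trivial.
\item Let $X\subset\cO$ be good. A tuple $(\Phi_{X,x})_{x\in X}$ comes from $\cU(\cO)(\mathbf{k})$ if and only if it extends to an element of $\CF_R(\mathbf{k})$.
\end{enumerate}
\end{thm}

Every finite subset of $\Qb$ is good for some $\cO$, so (3) describes the image of the motivic Galois group for every punctured line over $\Qb$.

\begin{rem}
For $\Z[1/2]$, the theorem of \cite{HS2} uses one finite set of punctures in all weights, and gives an explicit $2$-integral expansion in a basis. We do not extend these two features. In particular, we do not know whether the set $X$ in Corollary \ref{cor:curve} can be chosen independently of $k$.
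\end{rem}

\subsection{Structure of the article}

In Part \ref{part:one} we define the confluence relations (Section \ref{sec:def}) and show that they are motivic (Section \ref{sec:mot}). Part \ref{part:two} proves that they are complete. Section \ref{sec:st} studies Steinberg modules over $R$, Section \ref{sec:step1} relates the confluence relations to a homology group of $\GL_n(R)$, and Section \ref{sec:step2} computes this group. The results stated above are deduced in Section \ref{sec:proofs}.

\part{Confluence relations with good reduction}\label{part:one}

\section{Definition of confluence relations}\label{sec:def}

\subsection{The ground ring}

From now on $R$ is a ring of one of the following types:
\begin{itemize}
\item[(a)] a number field;
\item[(b)] the integral closure in $\Qb$ of some $\cO_{F,S}$, where $S$ may be empty or infinite.
\end{itemize}
Type (b) includes $\Qb$. A polynomial over $R$ is \emph{primitive} if its coefficients generate the unit ideal.

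\begin{lem}\label{lem:units}
The ring $R$ is a B\'ezout domain. For finitely many primitive polynomials in $R[t_1,\dots,t_m]$, there is a point of $R^m$ at which all of them take unit values.
\end{lem}

\begin{proof}
This is clear for type (a). A ring of type (b) is a localization of the B\'ezout domain $\Zb$. The product of the given polynomials is primitive, so it is a unit of $R$ times a primitive polynomial over $\Zb$. By Skolem's theorem \cite{Sk,CR}, a primitive polynomial over $\Zb$ takes a unit value at some point of $\Zb^m$.
\end{proof}

\subsection{Iterated integrals}

For a set $X$, let $\Q\langle X\rangle$ be the free associative algebra on the letters $e_a$ ($a\in X$). Let $X\subset\C$ be finite and $x\in X$. By a \emph{path to $x$ in $\C\setminus X$} we mean a homotopy class of paths from the tangential base point at $\infty$ given by the coordinate $1/t$ to the tangential base point at $x$ given by $t-x$. Such a path $\gamma$ comes in along the positive real axis and reaches $x$ from the right. Define a linear map $I_\gamma:\Q\langle X\rangle\to\C$ by the regularized integrals
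\[
I_\gamma(e_{a_1}\cdots e_{a_k})=I_\gamma(\infty;a_1,\dots,a_k;x)=\int_{s_1<\dots<s_k}\prod_{i=1}^k d\log(\gamma(s_i)-a_i).
\]
Put $\Phi_\gamma=\sum_wI_\gamma(w)w$, the sum being over all words. With $\mu=2\pi i$, the three elementary rules are as follows.
\begin{itemize}
\item[(R1)] $I_\gamma(1)=1$ and $I_\gamma(u\shuffle v)=I_\gamma(u)I_\gamma(v)$.
\item[(R2)] If $x\in X\subset X'$, and $\gamma$ is the image in $\C\setminus X$ of a path $\gamma'$ to $x$ in $\C\setminus X'$, then $I_{\gamma'}=I_\gamma$ on $\Q\langle X\rangle$.
\item[(R3)] Let $\eta$ be a path to $y\in X$. Let $\lambda$ be the loop which follows $\eta$, turns once counterclockwise around $y$, and returns along $\eta$. Then $\Phi_{\lambda\gamma}=\Phi_\eta\exp(\mu e_y)\Phi_\eta^{-1}\Phi_\gamma$.
\end{itemize}
Integrals between two finite punctures are the coefficients of the series $\Phi_\eta^{-1}\Phi_\gamma$, so we do not list them separately.

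\subsection{Confluence relations of good families}

\begin{defn}
A \emph{good family} consists of a finite set $P\subset R+Rz$ and a good set $\Sigma\subset R$ containing $0$, such that for distinct $p,q\in P$ the difference $p-q$ is either a unit or of the form $\epsilon(z-c)$ with $\epsilon\in R^\times$ and $c\in\Sigma\setminus\{0\}$.
\end{defn}

Fix a good family and write $q=a_q+b_qz$ for $q\in P$. Fix also an endpoint $p=a+bz\in P$. The sets
\[
X_0=\{a_q\mid q\in P\},\qquad X_\infty=\{b_q\mid q\in P\},\qquad X_p=\{a_q\mid q\in P,\ b_q=b\}
\]
are good, and $q\mapsto a_q$ is injective. We write $u\mapsto u|_{z=0}$ for the resulting isomorphism $\Q\langle P\rangle\simeq\Q\langle X_0\rangle$.

\begin{defn}
For $c\in\Sigma$, define a linear operator $\partial_c$ on $\Q\langle P\rangle$ by
\[
\partial_c(e_{p_1}\cdots e_{p_k})=\sum_{i=1}^k\bigl(\ord_{z=c}(p_{i+1}-p_i)-\ord_{z=c}(p_i-p_{i-1})\bigr)\,e_{p_1}\cdots\widehat{e_{p_i}}\cdots e_{p_k}.
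\]
Here $p_{k+1}=p$, and both $\ord_{z=c}(0)$ and $\ord_{z=c}(p_1-p_0)$ are read as $0$. For $p_i=a_i+b_iz$, put
\[
\ev(e_{p_1}\cdots e_{p_k})=\sum_{\substack{0\leq j\leq k\\ b_i=b\text{ for all }i>j}}e_{b_1}\cdots e_{b_j}\otimes e_{a_{j+1}}\cdots e_{a_k}.
\]
Finally, define $\varphi:\Q\langle P\rangle\to\Q\langle X_\infty\rangle\otimes\Q\langle X_p\rangle\otimes\Q\langle\Sigma\rangle$ by
\[
\varphi(u)=\sum_{l\geq0}\ \sum_{c_1,\dots,c_l\in\Sigma}\ev(\partial_{c_1}\cdots\partial_{c_l}u)\otimes e_{c_1}\cdots e_{c_l}.
\]
\end{defn}

Let $\alpha$ be a path to $b$ in $\C\setminus X_\infty$, $\beta$ a path to $a$ in $\C\setminus X_p$, and $\delta$ a path to $0$ in $\C\setminus\Sigma$. For large real $z$, let $\gamma(z)$ be the path to $p(z)$ which follows $z\alpha$ as far as the point $bz+\sqrt z$, and then follows $bz+\beta$. The points $q(z)$ stay distinct while $z$ runs along $\delta$, including at $z=0$. Thus $\gamma(z)$ deforms to a path $\gamma$ to $a$ in $\C\setminus X_0$. The \emph{confluence relations} are the identities
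\begin{itemize}
\item[(R4)] $I_\gamma(u|_{z=0})=(I_\alpha\otimes I_\beta\otimes I_\delta)(\varphi(u))$ for $u\in\Q\langle P\rangle$,
\end{itemize}
where the three factors on the right are multiplied.

\begin{prop}\label{prop:complex}
Complex-valued iterated integrals satisfy \textup{(R4)}.
\end{prop}

\begin{proof}
Let $f_u(z)$ be the integral along $\gamma(z)$ of $u$ evaluated at $z$. Goncharov's differential formula (\cite[Theorem 2.1]{Go}; see also \cite[Section 6]{HS2}) reads
\[
\frac{d}{dz}f_u(z)=\sum_{c\in\Sigma}\frac{f_{\partial_cu}(z)}{z-c}.
\]

We determine the behavior as $z\to+\infty$. Put $e=\sum_{q\in P}e_q$ and $e'=\sum_{b_q=b}e_q$. Let $\tilde\Phi_\alpha$ be obtained from $\Phi_\alpha$ by $e_y\mapsto\sum_{b_q=y}e_q$, and $\tilde\Phi_\beta$ from $\Phi_\beta$ by $e_{a_q}\mapsto e_q$. Cut $\gamma(z)$ at $bz+\sqrt z$. On the first piece substitute $t=zs$. There $d\log(s-q(z)/z)-d\log(s-b_q)$ has total variation $O(z^{-1/2})$. On the second piece, the forms $d\log(t-q(z))$ with $b_q\neq b$ have total variation $O(z^{-1/2})$. Hence the generating series of the two pieces are
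\[
z^{e}\,\tilde\Phi_\alpha\,z^{-e'/2}\qquad\text{and}\qquad z^{-e'/2}\,\tilde\Phi_\beta,
\]
up to an error $O(z^{-1/2}\log^Mz)$ in each coefficient, for some $M$. So, up to such an error, $f_u(z)$ is a polynomial in $\log z$ with constant term $(I_\alpha\otimes I_\beta)(\ev u)$.

It follows that along $\delta$
\[
f_u(z)=\sum_{l\geq0}\ \sum_{c_1,\dots,c_l}(I_\alpha\otimes I_\beta)(\ev(\partial_{c_1}\cdots\partial_{c_l}u))\,I(\infty;c_1,\dots,c_l;z).
\]
Indeed, by induction on the length of $u$ both sides have the same derivative, and they have the same constant term at $\infty$. Since $\partial_0=0$, we may put $z=0$.
\end{proof}

\begin{example}
Let $p_i=a_i+b_iz$ ($i=1,2,3$) have distinct $b_i$, let $c_{ij}$ be the root of $p_i-p_j$, and take $p=p_3$. Omitting the paths and the base point $\infty$, the relation for $u=e_{p_1}e_{p_2}$ is
\begin{align*}
I(a_1,a_2;a_3)={}&I(b_1,b_2;b_3)+I(b_2;b_3)I(c_{12};0)+I(b_1;b_3)\bigl(I(c_{23};0)-I(c_{12};0)\bigr)\\
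&+I(c_{23},c_{12};0)+I(c_{13},c_{23};0)-I(c_{13},c_{12};0).
\end{align*}
This is a form of the five-term relation.
\end{example}

\begin{defn}
Let $\cH_\CF(R)$ be the commutative $\Q$-algebra generated by a symbol $\mu$ and by symbols $I_\gamma(w)$, for all good $X\subset R$, paths $\gamma$ in $\C\setminus X$ and words $w$ in $X$, subject to (R1)--(R4). It is graded: $\mu$ has weight $1$, and the weight of $I_\gamma(w)$ is the length of $w$. Put $\fA_\CF(R)=\cH_\CF(R)/(\mu)$, and let $\fL_\CF(R)=\bigoplus_{n\geq1}\fL_{\CF,n}(R)$ be the space of indecomposables of $\fA_\CF(R)$.
\end{defn}

The loops $\lambda$ in (R3) generate the fundamental group. Hence, by (R2) and (R3), the image of $I_\gamma(w)$ in $\fA_\CF(R)$ depends only on $w$ and on the endpoint of $\gamma$. In particular $\fA_\CF(R)$ represents the functor $\CF_R$.

\section{Motivicity of confluence relations}\label{sec:mot}

\subsection{Motivic periods}

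For $\cO=\cO_{F,S}$, let $\fA(\cO)$ be the affine ring of $\cU(\cO)$ and $\fL(\cO)$ its Lie coalgebra of indecomposables. Let $\cH(\cO)$ be the algebra of effective motivic periods for the canonical fiber functor and the Betti realization given by $F\subset\C$. We use the following facts from \cite{DG}; see also \cite{Br1,Gl}.

\begin{itemize}
\item[(M1)] The graded Lie algebra of $\cU(\cO)$ is free, with generators of weight $m$ dual to $K_{2m-1}(\cO)\otimes\Q$. The algebra $\fA(\cO)$ is a polynomial algebra. The motivic $2\pi i$, again denoted by $\mu$, is not a zero divisor in $\cH(\cO)$, and $\cH(\cO)/(\mu)=\fA(\cO)$.
\item[(M2)] Inclusions of such rings induce injections on $\cH$, $\fA$ and $\fL$. Moreover, $\fL(\cO)$ is the largest graded Lie subcoalgebra of $\fL(F)$ whose weight one part is $\cO^\times\otimes\Q$.
\item[(M3)] For a good set $X\subset\cO$, the affine ring of the torsor of paths from $\infty$ to $x\in X$ is an ind-object of mixed Tate motives over $\cO$, with canonical realization $\Q\langle X\rangle$. The resulting periods $I^{\mathfrak m}_\gamma(w)\in\cH(\cO)$ satisfy (R1)--(R3).
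\item[(M4)] The realization functor consisting of the de Rham realization and the Hodge realizations for all embeddings $F\to\C$ is fully faithful \cite[Proposition 2.14]{DG}.
\end{itemize}
For $R$ of type (b), we define $\cH(R)$, $\fA(R)$ and $\fL(R)$ as the unions over the rings $\cO_{F,S}\subset R$, and we put $\cU(R)=\operatorname{Spec}\fA(R)$.

\subsection{Motivicity}

\begin{prop}\label{prop:motivic}
Motivic iterated integrals satisfy \textup{(R4)}.
\end{prop}

\begin{proof}
Choose a number field $F$ over which the family is defined. We regard $\varphi$ as a map
\[
\Q\langle X_0\rangle\to\Q\langle X_\infty\rangle\otimes\Q\langle X_p\rangle\otimes\Q\langle\Sigma\rangle
\]
between canonical realizations of ind-motives. It is graded, so it respects the weight and Hodge filtrations.

Fix an embedding $F\to\C$. The Betti realization of the source consists of the elements of its complexification which take rational values on all paths. The same holds for the target, with triples of paths. Proposition \ref{prop:complex}, applied to the conjugate family, says that $\varphi$ pulls back each triple $(\alpha,\beta,\delta)$ to a path $\gamma$. Thus $\varphi$ preserves the Betti realizations. By (M4) it comes from a morphism of ind-motives, and (R4) is the invariance of motivic periods under this morphism.
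\end{proof}

We therefore have a homomorphism $\re:\cH_\CF(R)\to\cH(R)$ with $I_\gamma(w)\mapsto I^{\mathfrak m}_\gamma(w)$ and $\mu\mapsto\mu$. We also write $\re$ for the induced maps on $\fA_\CF(R)$ and $\fL_\CF(R)$.

\part{Completeness of confluence relations}\label{part:two}

In this part we show that $\re$ is bijective. The essential point is bijectivity on indecomposables of weight $n\geq2$. We introduce a homology group $\cG_n(R)$ of $\GL_n(R)$ and proceed as follows.
\begin{enumerate}
\item We construct a surjection $\theta:\cG_n(R)\to\fL_{\CF,n}(R)$. For a number field, $\re\circ\,\theta$ is bijective by the theorem of Kupers, Rudenko and Sierra.
\item We compute $\cG_n(R)\otimes\RR$, functorially in $R$.
\item We compare $\cG_n(R)$ and $\cG_n(F)$ inside $\cG_n(\Qb)$.
\end{enumerate}

\section{Steinberg modules over $R$}\label{sec:st}

\subsection{Algebraic set-up}\label{subsec:setup}

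All $R$-modules below are free of finite rank. As $R$ is a B\'ezout domain, the direct summands of such a module $V$ are free, and they correspond to the subspaces of $V\otimes\operatorname{Frac}R$. A \emph{line} is a summand $[w]=Rw$ of rank one.

Let $\mathcal C$ be the category of functors from the groupoid of these modules to chain complexes of $\Q$-vector spaces. It is symmetric monoidal, with
\[
(A\otimes B)(V)=\bigoplus_{V=V'\oplus V''}A(V')\otimes B(V'').
\]
An \emph{algebra} is a commutative algebra $A$ in $\mathcal C$ with $A(0)=\Q$, and $A_+$ is its part of positive rank. The bar complex $\BarC A=\bigoplus_{l\geq0}(A_+[1])^{\otimes l}$ is an algebra under the shuffle product; we call $l$ the \emph{length}. The Harrison complex $\Har A$ is the complex of indecomposables of $\BarC A$. The first Eulerian idempotent gives a natural section $\Har A\to\BarC A$, which is a chain map, preserves length, and induces an isomorphism
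\begin{equation}\label{eq:hodge}
\Sym(\Har A)\simeq\BarC A.
\end{equation}
See \cite[Section 4.5]{Lo}. These statements rest on identities in the rational group rings of the symmetric groups, so they hold in $\mathcal C$.

Let $\Fl(V)$ be the complex spanned in degree $l$ by the flags of summands $0=V_0\subsetneq\dots\subsetneq V_l=V$. Its differential is $\sum_{0<i<l}(-1)^i(\text{omit }V_i)$. Direct sums and the Eilenberg--Zilber shuffle map make $\Fl$ an algebra. By the Solomon--Tits theorem, the homology of $\Fl(V)$ is concentrated in the top degree $\operatorname{rank}V$. The top cycles form the Steinberg module $\St(V)$, and $\St\subset\Fl$ is a quasi-isomorphic subalgebra.

Over a field, $\St(V)$ is spanned by the apartment classes $[v_1]\cdots[v_n]$ of bases, and
\begin{equation}\label{eq:apart}
\sum_{i=0}^n(-1)^i[v_0]\cdots\widehat{[v_i]}\cdots[v_n]=0
\end{equation}
for vectors in general position. Also $\St(V)=\bigoplus_{[v]\not\subset H}[v]\cdot\St(H)$ for a hyperplane $H$, each summand being isomorphic to $\St(H)$. In rank two we have
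\begin{equation}\label{eq:quad}
[v][w]=-[w][v],\qquad [v][w]=([v]-[w])[v-w].
\end{equation}

\begin{lem}\label{lem:lines}
Over $R$, the algebra $\St$ is generated by lines.
\end{lem}

\begin{proof}
Let $v_1,\dots,v_n$ be a basis of $V\otimes\operatorname{Frac}R$. Let $H_i\subset V$ be the summand corresponding to the span of the $v_j$ with $j\neq i$. It is the kernel of a primitive linear form. By Lemma \ref{lem:units} there is $v_0\in V$ with $V=Rv_0\oplus H_i$ for all $i$. By \eqref{eq:apart}, the apartment class of $v_1,\dots,v_n$ lies in $\sum_i[v_0]\cdot\St(H_i)$. We conclude by induction on $n$.
\end{proof}

\subsection{The Koszul property}

Let $V$ have rank $n\geq1$. The length $n$ part of $(\BarC\St)(V)$ lies in degree $2n$. It has as a basis the \emph{words} $[w_1|\cdots|w_n]$ of lines with direct sum $V$, and the shuffle product of words involves no signs. Let $Z(V)$ and $L(V)$ be the cycles of length $n$ in $(\BarC\St)(V)$ and $(\Har\St)(V)$, respectively.

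\begin{defn}
Let $v=(v_1,\dots,v_n)$ be a basis of $V$, and put $v_{n+1}=0$. The vectors $v_j-v_i$ ($1\leq i<j\leq n+1$) are the \emph{edges} of $v$. Define a sum of words $s(v)$ by $s(\emptyset)=1$ and
\[
s(v)=\sum_{i=1}^ns(v_1,\dots,\widehat{v_i},\dots,v_n)\,\big|\,\bigl([v_{i+1}-v_i]-[v_i-v_{i-1}]\bigr),
\]
where the bar means concatenation and $[v_1-v_0]$ is read as $0$.
\end{defn}

Thus $s(v)$ is the symbol of $I(\infty;v_1,\dots,v_n;0)$, and its letters are spanned by edges of $v$.

\begin{lem}
We have $s(v)\in Z(V)$.
\end{lem}

\begin{proof}
By induction, it is enough to show that multiplying the last two letters gives $0$. Consider the terms in which $v_i$ and $v_j$ are the first two vectors removed. If $|i-j|>1$, the two orders of removal cancel by anticommutativity. If $j=i+1$, write $(v_{i-1},v_i,v_{i+1},v_{i+2})=(a,x,y,b)$. The two orders contribute
\[
([y-b]-[y-a])([x-y]-[x-a])+([x-b]-[x-a])([y-b]-[x-y]),
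\]
where the lines involving $a$ are omitted if $i=1$. This vanishes by \eqref{eq:quad}, applied to the pairs $(x-b,y-b)$ and $(y-a,x-a)$.
\end{proof}

Let $C(v)\in L(V)$ be the class of $s(v)$. We extend $s$ and $C$ linearly to formal sums of bases. For a linear form $g:V\to R$ and a word with all $g(w_i)\in R^\times\cup\{0\}$, define a formal sum of bases by
\[
D_g[w_1|\cdots|w_n]=\begin{cases}\bigl(-w_1/g(w_1),\dots,-w_n/g(w_n)\bigr)&\text{if all }g(w_i)\neq0,\\0&\text{otherwise.}\end{cases}
\]
Over fields, the next proposition is known \cite{MNP,CRR,KRS1}.

\begin{prop}\label{prop:koszul}
\leavevmode
\begin{enumerate}
\item The homology of $(\BarC\St)(V)$ and of $(\Har\St)(V)$ is concentrated in length $n$, and $Z(V)\to L(V)$ is surjective.
\item Let $g:V\to R$ be surjective, and let $\zeta\in Z(V)$ be such that $g(w)\in R^\times\cup\{0\}$ for all its letters $[w]$. Then the class of $\zeta$ in $L(V)$ is $C(D_g\zeta)$.
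\end{enumerate}
\end{prop}

\begin{proof}
We restrict all functors to the summands of $V$ and forget the group actions. The tensor product is still defined and exact; we denote its unit by $\mathbf 1$. Fix a surjective $g$ and put $H=\ker g$. Let $\St_H\subset\St$ be the part supported on the summands of $H$, and let $E\subset\St$ be the span of the lines $[w]$ with $g(w)=-1$. Put
\[
A=\St_H\oplus E\cdot\St_H\subset\St.
\]
If $g(v)=g(w)=-1$, then $v-w\in H$. Hence $A$ is a subalgebra by \eqref{eq:quad}. By the decomposition with respect to a hyperplane recalled above, $A\simeq(\mathbf 1\oplus E)\otimes\St_H$ is free as a right $\St_H$-module.

The left $A$-module $A\otimes_{\St_H}\mathbf 1=\mathbf 1\oplus E$ is an extension of $\mathbf 1$ by $E$, and $A_+$ acts on $E$ by zero for reasons of rank. By change of rings we obtain exact sequences
\begin{equation}\label{eq:tor}
\Tor_l^{\St_H}(\mathbf 1,\mathbf 1)\to\Tor_l^A(\mathbf 1,\mathbf 1)\to\Tor_{l-1}^A(\mathbf 1,\mathbf 1)\otimes E.
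\end{equation}

(1) By induction on $n$, the first term of \eqref{eq:tor} is concentrated in rank $l$. By induction on $l$, so is the second. Now take a cycle of length $l<n$ in $(\BarC\St)(V)$. By Lemma \ref{lem:lines}, it is written in terms of products of finitely many lines. By Lemma \ref{lem:units}, we can choose $g$ with unit values on generators of all these lines. The cycle then lies in $\BarC A$, where it is a boundary. The assertions on $\Har\St$ follow because it is a direct summand of $\BarC\St$.

(2) On cycles consisting of words, the first map in \eqref{eq:tor} is the inclusion. Up to sign, the second map keeps the words whose last letter is in $E$ and detaches that letter. Thus detaching a last letter in $E$ from a cycle gives a cycle. Moreover, a cycle with no word ending in $E$ has all its letters in $H$.

Let $\zeta\neq0$, and let $m$ be the largest integer such that some word of $\zeta$ ends with $m$ letters in $E$. Then $m\geq1$, since $V\neq H$. Write the sum of these words as
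\[
\sum_{w}y_w\,|\,[w_1|\cdots|w_m],\qquad w=(w_1,\dots,w_m),\quad g(w_i)=-1.
\]
By the preceding paragraph, each $y_w$ is a cycle with letters in $H$. Each letter of $s(w)$ lies in $E$ or in $H$. The only word of $s(w)$ with all letters in $E$ is $[w_1|\cdots|w_m]$, and its coefficient is $1$. Hence $\zeta-\sum_wy_w\shuffle s(w)$ is a cycle of $\BarC A$ which is zero or has a smaller $m$. We repeat this until we reach zero. The term subtracted for $m=n$ is $s(D_g\zeta)$, and the terms subtracted for $m<n$ are decomposable.
\end{proof}

Let $M(V)$ be the $\Q$-span of the ordered bases of $V$ modulo the shuffle relations $(v_1,\dots,v_m)\shuffle(v_{m+1},\dots,v_n)=0$ for $0<m<n$. For $n\geq2$ put
\[
\cG_n(R)=H_1(\GL_n(R);L(R^n)).
\]

\begin{cor}\label{cor:G}
The map $C$ induces a surjection $M(V)\to L(V)$. If $N(V)$ is its kernel, then $\cG_n(R)=N(R^n)_{\GL_n(R)}$ for $n\geq2$.
\end{cor}

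\begin{proof}
Apply Proposition \ref{prop:koszul}(2) to $s(v_1,\dots,v_m)\shuffle s(v_{m+1},\dots,v_n)$, with $g(v_i)=-1$ for all $i$. This shows that $C$ kills the shuffle relations. By Lemma \ref{lem:units}, every element of $Z(V)$ satisfies the hypothesis of (2) for some $g$, so $C$ is surjective. The $\GL_n(R)$-module $M(R^n)$ is induced from the symmetric group, hence projective. Its coinvariants vanish, because all bases are conjugate and a shuffle relation has positive coefficients. The long exact homology sequence gives the last claim.
\end{proof}

\section{Step 1: the surjection $\cG_n(R)\to\fL_{\CF,n}(R)$}\label{sec:step1}

\subsection{Confluence relations modulo products}

Let $\langle a_1,\dots,a_n;x\rangle\in\fL_{\CF,n}(R)$ be the class of $I_\gamma(e_{a_1}\cdots e_{a_n})$, where $\gamma$ is a path to $x$.

\begin{lem}\label{lem:wt1}
The map $\re:\fL_{\CF,1}(R)\to\fL_1(R)=R^\times\otimes\Q$ is bijective.
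\end{lem}

\begin{proof}
The family $P=\{a+bz\}$ gives $\langle a;a\rangle=\langle b;b\rangle+\langle a;a\rangle$, so $\langle b;b\rangle=0$. For units $x,y$, the family $\{a+bz,\ a+x+(b+y)z\}$ gives
\[
\langle a;a+x\rangle=\langle b;b+y\rangle+\langle-x/y;0\rangle.
\]
Hence $\langle a;a+x\rangle$ is independent of $a$ and is a homomorphism in $x$. This gives a surjection $R^\times\otimes\Q\to\fL_{\CF,1}(R)$ whose composite with $\re$ is the identity.
\end{proof}

In the rest of this section $V=R^n$ with $n\geq2$.

\begin{defn}
Let $v$ be a basis of $V$. A nonzero linear form $g:V\to R$ is \emph{good} (resp.\ \emph{generic}) for $v$ if its values on the edges of $v$ lie in $R^\times\cup\{0\}$ (resp.\ $R^\times$). For good $g$, a form $h$ is \emph{transversal} to $(v,g)$ if it is generic for $v$ and
\[
h(w)/g(w)-h(w')/g(w')\in R^\times
\]
for all distinct edges $w,w'$ of $v$ with $g(w)g(w')\neq0$.
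\end{defn}

Two distinct edges are part of a basis, so each condition asks that a primitive linear form in $h$ take a unit value. By Lemma \ref{lem:units}, finitely many pairs $(v,g)$ have a common transversal form.

If $g$ is good for $v$, then Proposition \ref{prop:koszul}(2) shows that
\[
r(v,g)=v-D_gs(v)
\]
lies in $N(V)$. A form $h$ transversal to $(v,g)$ is generic for every basis occurring in $r(v,g)$. For a basis $v$ and a form $h$ generic for it, we abbreviate $\langle h(v_1),\dots,h(v_n);0\rangle$ to $\langle h(v)\rangle$, and we extend this notation linearly to sums of bases.

\begin{lem}\label{lem:linear}
Let $g$ be good for $v$, let $h$ be transversal to $(v,g)$, and let $b\in R$. Then
\[
\langle h(r(v,g))\rangle=\langle g(v_1)+b,\dots,g(v_n)+b;b\rangle.
\]
\end{lem}

\begin{proof}
Put $p_i=h(v_i)+(g(v_i)+b)z$ for $1\leq i\leq n+1$. Let $\Sigma$ consist of $0$ and the numbers $-h(w)/g(w)$, for the edges $w$ with $g(w)\neq0$. By transversality this is a good family. Consider (R4) for $u=e_{p_1}\cdots e_{p_n}$ and $p=p_{n+1}$, modulo products. The left side is $\langle h(v)\rangle$.

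On the right, the terms with $0<l<n$ are products. In the term $l=0$, the index $j=0$ does not occur in $\ev(u)$ because $g\neq0$. So this term contributes $\langle g(v_1)+b,\dots,g(v_n)+b;b\rangle$. Finally, comparing the definitions of $\partial_c$ and $s(v)$ shows that the term $l=n$ contributes $\langle h(D_gs(v))\rangle$.
\end{proof}

\subsection{Construction of $\theta$}

\begin{prop}\label{prop:theta}
There is a surjection $\theta:\cG_n(R)\to\fL_{\CF,n}(R)$, natural in $R$, such that
\begin{equation}\label{eq:theta}
\theta(r(v,g))=\langle g(v_1)+b,\dots,g(v_n)+b;b\rangle
\end{equation}
whenever $g$ is good for $v$ and $b\in R$.
\end{prop}

\begin{proof}
Let $\xi=\sum m_vv$ be a formal sum of bases with $C(\xi)=0$. Choose $g$ generic for all these bases and put $\theta(\xi)=\langle g(\xi)\rangle$. If $h$ is transversal to all the pairs $(v,g)$, then Lemma \ref{lem:linear} gives
\[
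\langle h(\xi)\rangle-\langle g(\xi)\rangle=\langle h(D_gs(\xi))\rangle.
\]
Since $C(\xi)=0$, the element $s(\xi)$ is a linear combination of shuffle products of nonempty words. Sorting words by their sets of letters, we may assume that each of these products uses the letters of a word occurring in some $s(v)$. Then $D_g$ turns it into a shuffle relation among bases for which $h$ is generic. So the right side vanishes by (R1). Two choices of $g$ have a common $h$, and therefore $\theta(\xi)$ does not depend on $g$.

By (R1), $\theta$ is well defined on $N(V)$. It is $\GL_n(R)$-invariant because it is independent of $g$. By Corollary \ref{cor:G} it defines a map on $\cG_n(R)$, and \eqref{eq:theta} is Lemma \ref{lem:linear}. Every generator of $\fL_{\CF,n}(R)$ has the form \eqref{eq:theta}, except for $\langle b,\dots,b;b\rangle$, which vanishes by (R1).
\end{proof}

\subsection{The case of a number field}

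Let $F$ be a number field. Every nonzero linear form on $F^n$ is good for every basis. Up to a sign depending only on $n$, the motivic correlator $\operatorname{Cor}(x_0,\dots,x_n)\in\fL_n(F)$ is the class of $I^{\mathfrak m}(\infty;x_1,\dots,x_n;x_0)$. We use the following theorem, which we state in our notation.

\begin{thm}[{Kupers--Rudenko--Sierra \cite[Theorem C.a]{KRS1}, \cite[Theorem A]{KRS2}}]\label{thm:KRS}
The space $\fL_n(F)$ is spanned by the elements $\operatorname{Cor}(x_0,\dots,x_n)$, with $x_i\in F$ not all equal. All relations among them follow from translation invariance, cyclic symmetry, the shuffle relations in $x_1,\dots,x_n$, and the decomposition relations
\[
\operatorname{Cor}(0,h(v))-\operatorname{Cor}(0,g(v))=\sum_w\varepsilon_w\operatorname{Cor}\Bigl(0,\frac{h(w_1)}{g(w_1)},\dots,\frac{h(w_n)}{g(w_n)}\Bigr).
\]
Here $g,h$ are nonzero linear forms, $s(v)=\sum_w\varepsilon_w[w_1|\cdots|w_n]$, and terms with some $g(w_i)=0$ are omitted.
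\end{thm}

In \cite{KRS1} the last sum is indexed by the symbol of the correlator, which is $s(v)$ modulo shuffles. The next corollary is a restatement of the theorem; we check it for our map $\theta$.

\begin{cor}\label{cor:field}
The map $\re\circ\,\theta:\cG_n(R)\to\fL_n(R)$ is bijective if $R$ is a number field or $\Qb$.
\end{cor}

\begin{proof}
By passing to the limit, we may assume that $R=F$ is a number field. For $0\neq x\in F^n$, let $\{x\}\in\cG_n(F)$ be the class of $r(v,g)$, where $g(v)=x$. Each $D_g$ induces a map $L(V)\to M(V)$, and $\xi=\xi-D_gC(\xi)$ for $\xi\in N(V)$. So the elements $\{x\}$ span $\cG_n(F)$. We show that
\[
\operatorname{Cor}(x_0,\dots,x_n)\mapsto\{(x_1-x_0,\dots,x_n-x_0)\}
\]
respects the relations in Theorem \ref{thm:KRS}. This is clear for translations and shuffles.

Since $C(v)=C(D_gs(v))$, we have $r(v,h)-r(v,g)=(1-D_hC)D_gs(v)$. Thus
\[
\{h(v)\}-\{g(v)\}=\sum_w\varepsilon_w\bigl\{(-h(w_i)/g(w_i))_i\bigr\}.
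\]
Replacing $(g,h)$ by $(-g,-h)$ shows that $\{x\}-\{-x\}$ is independent of $x$. Being odd in $x$, it is zero. This gives the decomposition relations.

The cyclic rotation corresponds to the basis $v'=(v_2-v_1,\dots,v_n-v_1,-v_1)$. The only word of $s(v')$ with all letters among the $[v_i]$ is $[v_1|\cdots|v_n]$, with coefficient $1$. So $C(v')=C(v)$ by Proposition \ref{prop:koszul}(2). Hence $\{g(v)\}-\{g(v')\}$ is the class of $v-v'\in N(V)$, whatever $g$ is. Summing over the $n+1$ rotations of $g$ shows that this class is zero.

We obtain a surjection $\kappa:\fL_n(F)\to\cG_n(F)$, and $\re\circ\,\theta\circ\kappa=\pm\mathrm{id}$ by \eqref{eq:theta}. The claim follows.
\end{proof}

\section{Step 2: the computation of $\cG_n(R)\otimes\RR$}\label{sec:step2}

In this section $R$ is a ring of type (b) or a totally imaginary number field.

\subsection{The homology of $\GL_n(R)$}

Put $W_1(R)=R^\times\otimes\RR$. For $m\geq2$, let $W_m(R)$ be the space of locally constant real functions $f$ on the profinite set of embeddings $\tau:\operatorname{Frac}R\to\C$ such that $f(\bar\tau)=(-1)^{m-1}f(\tau)$. Put $W(R)=\bigoplus_{m\geq1}W_m(R)$.

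We define homogeneous cocycles $c_m$ of degree $2m-1$ on $\GL_n(R)$ with values in $W_m(R)$. Let $c_1(g_0,g_1)=\det(g_0^{-1}g_1)\otimes1$. For $m\geq2$, the form
\[
\omega_m=i^{1-m}\operatorname{tr}\bigl((Y^{-1}dY)^{2m-1}\bigr)
\]
on positive definite Hermitian matrices is real, closed and invariant under $\GL_n(\C)$. The map $Y\mapsto\bar Y$ multiplies it by $(-1)^{m-1}$. Following Hamida \cite{Ha}, let $c_m(g_0,\dots,g_{2m-1})(\tau)$ be the integral of $\omega_m$ over the affine simplex with vertices $\tau(g_j)\tau(g_j)^*$.

The form $\omega_m$ is additive on block diagonal matrices. By the Amitsur--Levitzki theorem it vanishes on matrices of size less than $m$ (compare \cite{Br2}). So $c_m$ is compatible with $\GL_n\subset\GL_{n+1}$, and
\begin{equation}\label{eq:levi}
\text{the cochain $c_n$ vanishes identically on $\GL_j(R)\times\GL_{n-j}(R)$ for $0<j<n$.}
\end{equation}

\begin{prop}\label{prop:homology}
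For $n\geq1$, the cup products of the $c_m$ induce an isomorphism
\[
H_*(\GL_n(R);\RR)\simeq\Lambda W_1(R)\otimes\dots\otimes\Lambda W_n(R),
\]
where $W_m(R)$ is placed in degree $2m-1$.
\end{prop}

\begin{proof}
The case $n=1$ is clear, so let $n\geq2$. We first show that
\begin{equation}\label{eq:SL}
H_*(\SL_n(R);\RR)\simeq\Lambda W_2(R)\otimes\dots\otimes\Lambda W_n(R).
\end{equation}
Let $F$ be totally imaginary with $r_2$ complex places. By the theorem of Borel and Yang \cite{BY}, $H^*(\SL_n(F);\RR)$ is the continuous cohomology of $\SL_n(\C)^{r_2}$. By the van Est isomorphism, this is the exterior algebra on $\omega_2,\dots,\omega_n$, taken at each place. This proves \eqref{eq:SL} for $F$.

Next, for every arithmetic subgroup $\Gamma\subset\SL_n(F)$, the map $H_j(\Gamma;\RR)\to H_j(\SL_n(F);\RR)$ is bijective when $j$ is less than the real rank $r_2(n-1)$; see Bader--Sauer \cite[Section 1]{BS}, and also Li--Sun \cite{LS}. The same is then true for $\Gamma=\SL_n(\cO_{F,S})$ with $S$ finite. Indeed, this group acts on the product of the Bruhat--Tits buildings at $S$, which is contractible. The stabilizers of cells are arithmetic, and by strong approximation a chamber is a strict fundamental domain. In the spectral sequence of this action, each row $j<r_2(n-1)$ is the cellular complex of the chamber with constant coefficients $H_j(\SL_n(F);\RR)$. This proves the assertion.

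A ring of type (b) is the directed union of such rings $\cO_{F,S}$, with $r_2\to\infty$. Passing to the limit gives \eqref{eq:SL} in all degrees.

Finally, $\SL_n(R)\times R^\times\to\GL_n(R)$ has finite kernel, and its image is normal with abelian torsion quotient. So it is surjective on real homology. The class of $c_1$ pulls back to $n$ times the tautological class of $R^\times$. For $m\geq2$, the class of $c_m$ pulls back to a class coming from $\SL_n(R)$, because $\omega_m$ is unchanged when $Y$ is multiplied by a positive function. Hence the composite
\[
H_*(\SL_n(R)\times R^\times;\RR)\twoheadrightarrow H_*(\GL_n(R);\RR)\to\Lambda W_1(R)\otimes\dots\otimes\Lambda W_n(R)
\]
is bijective, and so is the second map.
\end{proof}

\subsection{Two spectral sequences}

Let $\coLie(W)$ be the space of indecomposables of the shuffle algebra on $W=\bigoplus_mW_m$. It is graded by giving $W_m$ weight $m$.

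\begin{prop}\label{prop:rho}
For $n\geq2$ there is an isomorphism $\cG_n(R)\otimes\RR\simeq\coLie(W(R))_n$, natural with respect to inclusions of rings.
\end{prop}

\begin{proof}
For $A\in\mathcal C$, let $\hh_{n,d}(A)$ be the hyperhomology $H_d(\GL_n(R);A(R^n)\otimes\RR)$; we call $n$ the rank and $d$ the degree. By Shapiro's lemma and the K\"unneth formula, $\hh$ is a symmetric monoidal functor to bigraded real vector spaces. For an algebra $A$, the length filtration is finite in each rank, and it gives a spectral sequence
\begin{equation}\label{eq:ss}
(E^1,d^1)=\Har(\hh A)\ \Longrightarrow\ \hh(\Har A).
\end{equation}
We apply this to $\St$ and to the constant algebra $T$, given by $T(V)=\Q$.

\emph{The algebra $\St$.} The length $l$ part of $(\BarC T)(V)$ is spanned by the ordered decompositions $V=V_1\oplus\dots\oplus V_l$ into nonzero summands. Taking partial sums gives a morphism of algebras $\BarC T\to\Fl$. In each length, the induced map on $\hh$ is a sum of maps from the homology of a block diagonal subgroup to the homology of the corresponding block triangular subgroup. By Nesterenko--Suslin \cite[Theorem 1.11]{NS}, these maps are bijective provided that, for every $m$, the ring has $m$ elements all of whose nonempty partial sums are units. This condition holds by Lemma \ref{lem:units}. With \eqref{eq:hodge} we get isomorphisms of algebras
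\[
\hh\,\St\simeq\hh\,\Fl\simeq\hh(\BarC T)\simeq\Sym\hh(\Har T).
\]
The Harrison homology of a free graded-commutative algebra is its space of generators, in length one. So \eqref{eq:ss} for $\St$ gives $\hh_{n,d+1}(\Har\St)\simeq\hh_{n,d}(\Har T)$. By Proposition \ref{prop:koszul}(1), $(\Har\St)(R^n)$ is quasi-isomorphic to $L(R^n)$ placed in degree $2n$. Hence
\begin{equation}\label{eq:GT}
\cG_n(R)\otimes\RR=\hh_{n,2n+1}(\Har\St)\simeq\hh_{n,2n}(\Har T).
\end{equation}

\emph{The algebra $T$: the page $E^2$.} Put $B=\hh T=\bigoplus_nH_*(\GL_n(R);\RR)$, and let $\sigma\in H_0(\GL_1(R);\RR)$ be the generator. Multiplication by $\sigma$ is stabilization. By Proposition \ref{prop:homology}, $\sigma$ is not a zero divisor. Also, the part of $B/\sigma B$ of rank $n\geq1$ vanishes in degrees less than $2n-1$, and $c_n$ identifies its part of degree $2n-1$ with $W_n$.

Let $\RR\oplus W$ be the algebra with $W\cdot W=0$, where $W_n$ has rank $n$ and degree $2n-1$. By \eqref{eq:levi}, the cocycles $c_n$ define a homomorphism $c:B\to B/\sigma B\to\RR\oplus W$. Consider
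\[
\Har B\to\Har(B/\sigma B)\to\Har(\RR\oplus W)=\coLie(W).
\]
The first map is a quasi-isomorphism in ranks at least $2$. This follows from the Jacobi--Zariski sequence, since $B$ is free over $\RR[\sigma]$ and the Harrison homology of $\RR[\sigma]$ lies in rank one. In rank $n$, the middle complex vanishes in degrees less than $2n$, and the last complex is concentrated in degree $2n$. The second map is bijective on chains of degree $2n$, hence also on homology of that degree. Thus, in rank $n\geq2$, the page $E^2$ of \eqref{eq:ss} for $T$ vanishes in degrees less than $2n$, and $c$ maps its part of degree $2n$ isomorphically onto $\coLie(W)_n$.

\emph{The algebra $T$: higher differentials.} Let $\mathsf B=\bigoplus_nC_*(\GL_n(R);\RR)$ be the sum of the normalized chain complexes. Block sum and the Eilenberg--Zilber map make it an associative differential graded algebra. Since \eqref{eq:levi} holds for cochains, $c$ is induced by a morphism of differential graded algebras $\mathsf B\to\RR\oplus W$. The Eilenberg--Zilber maps and the standard decompositions of $R^n$ give a chain map
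\[
\BarC\mathsf B\to\bigoplus_nC_*\bigl(\GL_n(R);(\BarC T)(R^n)\otimes\RR\bigr).
\]
It respects the length filtrations, and it is bijective on $E^1$ by Shapiro's lemma. Using the section $\Har T\to\BarC T$, we obtain a filtered map
\begin{equation}\label{eq:reg}
\hh(\Har T)\to\hh(\BarC T)\simeq H_*(\BarC\mathsf B)\to\BarC(\RR\oplus W)\to\coLie(W),
\end{equation}
together with a morphism of spectral sequences which on $E^1$ is $\Har(c)$. All differentials of the target are zero.

Fix $n\geq2$. On $E^2$ this morphism is injective in degree $2n$, so no later differential enters that degree. None leaves it, since the lower degrees vanish. Hence \eqref{eq:reg} is bijective in bidegree $(n,2n)$. Together with \eqref{eq:GT} this proves the proposition, as all the maps used are natural in $R$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{prop}\label{prop:lie}
For $R$ of type \textup{(a)} or \textup{(b)}, the map $\re:\fL_\CF(R)\to\fL(R)$ is bijective.
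\end{prop}

\begin{proof}
Weight one is Lemma \ref{lem:wt1}. Let $n\geq2$. Since $\theta$ is surjective, it is enough to show that $\re\circ\,\theta:\cG_n(R)\to\fL_n(R)$ is bijective. For type (a) this is Corollary \ref{cor:field}, so let $R$ be of type (b).

The map $W(R)\to W(\Qb)$ is injective. By Proposition \ref{prop:rho}, so is $\cG_n(R)\to\cG_n(\Qb)$. By Corollary \ref{cor:field} for $\Qb$, the map $\re\circ\,\theta$ is therefore injective on $\cG_n(R)$.

For surjectivity, let $\cO=\cO_{F,S}\subset R$, with $F$ totally imaginary and $S$ finite. It is enough to show that the image contains $\fL_n(\cO)$. Let $R_0\subset R$ be the integral closure of $\cO$ in $\Qb$. By Proposition \ref{prop:rho}, both $\cG_n(R_0)$ and $\cG_n(F)$ are subspaces of $\cG_n(\Qb)$, and their intersection $\cG'$ satisfies
\[
\cG'\otimes\RR\simeq\coLie(W(R_0))_n\cap\coLie(W(F))_n=\coLie\bigl(W(R_0)\cap W(F)\bigr)_n.
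\]
The space $W(R_0)\cap W(F)$ is $\cO^\times\otimes\RR$ in weight $1$. In weight $m\geq2$ it is $W_m(F)$, whose dimension $r_2$ is the rank of $K_{2m-1}(\cO)$ by Borel's theorem. By (M1), $\cG'$ and $\fL_n(\cO)$ thus have the same finite dimension.

Now $\re\circ\,\theta$ maps $\cG'$ injectively into $\fL(R_0)\cap\fL(F)$. This intersection is a Lie subcoalgebra of $\fL(F)$ with weight one part $\cO^\times\otimes\Q$, so it lies in $\fL(\cO)$ by (M2). Hence $\cG'$ maps onto $\fL_n(\cO)$.
\end{proof}

\begin{thm}\label{thm:main}
For $R$ of type \textup{(a)} or \textup{(b)}, the maps
\[
\re:\fA_\CF(R)\to\fA(R)\qquad\text{and}\qquad\re:\cH_\CF(R)\to\cH(R)
\]
are isomorphisms.
\end{thm}

\begin{proof}
By Proposition \ref{prop:lie}, the first map is bijective on indecomposables, hence surjective. As $\fA(R)$ is a polynomial algebra, this map has a graded section which is a homomorphism. The section is bijective on indecomposables, so it is surjective too. Thus the first map is an isomorphism.

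The second map is then surjective, by induction on the weight. Let $\xi$ be a homogeneous element of its kernel. It vanishes in $\fA_\CF(R)$, so $\xi=\mu\xi'$. Since $\mu$ is not a zero divisor in $\cH(R)$, the element $\xi'$ also lies in the kernel. By induction on the weight, $\xi'=0$.
\end{proof}

This proves Theorem \ref{thm:intro}, because by (R3) the element $\mu$ is a difference of two iterated integrals.

\begin{proof}[Proof of Corollary \ref{cor:curve}]
The part of $\cH(\cO_{F,S})$ of weight at most $k$ is finite-dimensional. By Theorem \ref{thm:main}, it is expressed by integrals on finitely many good sets $X_1,\dots,X_r$. By Lemma \ref{lem:units} there are $t_i\in R$ such that $(x+t_i)-(y+t_j)$ is a unit for all $x\in X_i$ and $y\in X_j$ with $i\neq j$. Then $X=\bigcup_i(X_i+t_i)$ is good. Translations do not change motivic iterated integrals, so $X$ has the required property by (R2).
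\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:galois}]
(1) The image of $I_\gamma^{\mathfrak m}(w)$ in $\fA(R)$ is the function sending $g$ to the coefficient of $w$ in $g({}_\infty1_x)$. Since $\fA_\CF(R)$ represents $\CF_R$, the claim is Theorem \ref{thm:main}.

(2) By functoriality, $\Gal(\Qb/F)$ acts on $\fA(R)$, and it acts on iterated integrals through the punctures. Let $\fA'$ be the largest Hopf subalgebra which is fixed pointwise. It is graded and contains $\fA(\cO)$. Its primitive elements of weight $m$ lie in
\[
(K_{2m-1}(R)\otimes\Q)^{\Gal(\Qb/F)}=K_{2m-1}(\cO)\otimes\Q.
\]
A connected graded coalgebra embeds in the tensor coalgebra on its primitive elements. By (M1), $\dim\fA'_n\leq\dim\fA_n(\cO)$ for all $n$. Hence $\fA'=\fA(\cO)$.

(3) Since $\fL(\cO)\to\fL(R)$ is injective, $\fA(R)$ is a polynomial algebra over $\fA(\cO)$. So $\cU(R)(\mathbf{k})\to\cU(\cO)(\mathbf{k})$ is surjective, and the claim follows from (1).
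\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Put $\cO=\cO_F[1/N]$. A good subset of $\cO$ injects into a residue field of characteristic $2$, so it has at most $2^d$ elements. After a map $t\mapsto\epsilon t+b$ with $\epsilon\in\cO^\times$ and $b\in\cO$, a good set with at least two elements contains $0$ and $1$. Each of its other elements $x$ satisfies $x,1-x\in\cO^\times$. By the Siegel--Mahler theorem on the unit equation, there are finitely many such $x$.

In weight $n\geq2$, these affine maps change an iterated integral only by products. So the integrals on good subsets of $\cO$ span a subspace of $\fL_n(F)$ of dimension $O(2^{dn})$. On the other hand, if $N$ has $\nu$ distinct prime factors, then $\dim\fL_n(\Z[1/N])\geq(1+o(1))\nu^n/n$ by (M1) and Witt's formula. Since $\nu>2^d$, that subspace does not contain $\fL_n(\Z[1/N])$ for large $n$.
\end{proof}

\end{document}
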